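\documentclass[a4paper]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\aut}{\mathrm{Aut}_{\K}}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title{On the homomorphisms and the automorphism groups of skein algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Sk(\Sigma)$ be the Kauffman bracket skein algebra of a compact connected oriented surface, at a parameter which is not a root of unity. We prove that if $\Sigma$ has genus at least two, then every algebra homomorphism from $\Sk(\Sigma)$ to the skein algebra of any surface $\Sigma'$ is induced by an embedding of $\Sigma$ in $\Sigma'$, up to signs given by a class in $H^1(\Sigma;\Z/2)$. If moreover $\Sigma$ is closed, every endomorphism of $\Sk(\Sigma)$ is therefore an automorphism. We also find the automorphism group of every noncommutative $\Sk(\Sigma)$, in any genus: it is generated by the sign changes and the mapping class group.
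\end{abstract}

\noindent{\it Keywords:} skein algebra; automorphisms; mapping class group; quantum torus; measured foliations.

\smallskip
\noindent{\it 2020 Mathematics Subject Classification:} 57K31, 16W20, 57K20, 16W70.

\section*{Introduction}

Let $\Sigma$ be a compact connected oriented surface. Its Kauffman bracket skein algebra $\Sk(\Sigma)$ depends on a parameter $A$, and quantizes the $\mathrm{SL}_2$-character variety of $\Sigma$, whose coordinate ring is obtained at $A=-1$. Two kinds of homomorphisms are evident. An orientation preserving embedding $j:\Sigma\to\Sigma'$ induces $j_*:\Sk(\Sigma)\to\Sk(\Sigma')$, and a class $\chi\in H^1(\Sigma;\Z/2)$ acts on $\Sk(\Sigma)$ by multiplying a link $L$ by $(-1)^{\chi(L)}$. We call the composites $j_*\chi$ \emph{geometric}. The problem considered here is whether there are any other automorphisms or, more generally, any other homomorphisms.

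At the commutative value $A=-1$, March\'e and Simon~\cite{MS21} showed that the automorphism group of the character variety of a closed hyperbolic surface is a finite extension of the mapping class group. Their proof identifies measured laminations among the valuations, by means of actions of the surface group on trees. For noncommutative skein algebras the center is known~\cite{PS19}, and so are generators~\cite{Sa24} and embeddings in (localized) quantum tori~\cite{BW11,DS25}. To our knowledge, however, their automorphism groups have not been determined beyond the smallest surfaces. Homomorphisms which are not assumed invertible are usually harder to control. For the Weyl algebra this is the subject of a well-known question of Dixmier~\cite{Di68}. For mapping class groups, Aramayona and Souto~\cite{AS12} proved that nontrivial homomorphisms come from embeddings under bounds on the two genera, and without such bounds there are other homomorphisms~\cite{ALS09}.

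Quantum algebras of Lie type are much better understood. Alev and Chamarie~\cite{AC92} computed the automorphism groups of several of them. Launois and Lopes~\cite{LL06} treated $U_q(\mathfrak{sl}_4^+)$ by finding first the images of the elements which $q$-commute with the generators. The hardest part of that step is done inside a quantum torus and then transferred back, and a comparison of degrees finishes the proof. Yakimov~\cite{Ya14} later dealt with all $U_q^+(\mathfrak g)$ through a rigidity theorem for quantum tori.

We turn to skein algebras, with $A$ not a root of unity. We prove that \emph{if $\Sigma$ has genus at least two, then every homomorphism $\Sk(\Sigma)\to\Sk(\Sigma')$ is geometric}, with no restriction on $\Sigma'$ or on the number of boundary components. In genus one the same holds for injective homomorphisms (Theorem~\ref{T:main}). We also prove that \emph{every isomorphism between noncommutative skein algebras is geometric}, in any genus, which gives their automorphism groups (Theorem~\ref{T:aut}).

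The plan is as follows. We use a recurrence, which we call a \emph{ladder}, satisfied by a curve $\alpha$ and the Dehn twists along $\alpha$ of a curve meeting it once. The main step is to show that a noncentral element $x$ with a ladder involves only one nonperipheral curve. Granting this, a comparison of degrees shows in Section~\ref{S:hom} that nonseparating curves go to curves, and the embedding is then built one handle at a time.

The main step is carried out in Section~\ref{S:lad}. As in~\cite{LL06}, quantum tori play a role: we use a family of them, formed by the leading terms of $\Sk(\Sigma)$ with respect to the generic measured foliations. In each of these tori, $x$ $q$-commutes with the distant terms of its ladder. To return to $\Sk(\Sigma)$ we integrate over the family. The ladder produces a divergence free vector field along which the degree of $x$ changes at a constant rate, and this forces the degree of $x$ to vanish on a hypersurface.

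\section{Basic aspects of $\Sk(\Sigma)$}\label{S:basic}

Throughout, $\K$ is a field of characteristic different from $2$, and $A\in\K^*$ is not a root of unity. Homomorphisms are $\K$-linear and unital. Surfaces are compact, connected and oriented. A \emph{curve} is the isotopy class of a simple closed curve which does not bound a disc. It is \emph{peripheral} if it is parallel to a boundary component. We write $i(\cdot,\cdot)$ for the geometric intersection number and $\tau_a$ for the Dehn twist along $a$. For standard facts on curves we refer to~\cite{FM12}.

\subsection{Skein relations}

The algebra $\Sk(\Sigma)=\Sk_A(\Sigma)$ is spanned by the isotopy classes of framed links in $\Sigma\times[0,1]$, multiplied by stacking. A crossing equals $A$ times one smoothing plus $A^{-1}$ times the other, and a trivial loop equals $-A^2-A^{-2}$. The peripheral curves generate a central polynomial subalgebra $Z$. By a \emph{multicurve} we mean a possibly empty union of disjoint nonperipheral curves, with parallel copies allowed. The multicurves form a basis of $\Sk(\Sigma)$ over $Z$ (see~\cite{PS19}). Thus $\Sk(\Sigma)=Z$ if $\Sigma$ is a sphere with at most three holes.

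We need the following relations of Bullock and Przytycki~\cite{BP00}. If $i(\alpha,\beta)=1$, then
\begin{equation}\label{E:one}
\alpha\beta=A\gamma+A^{-1}\gamma',\qquad \beta\alpha=A^{-1}\gamma+A\gamma',
\end{equation}
where $\gamma,\gamma'$ are the curves $\tau_\alpha^{\pm1}\beta$. The boundary of the one-holed torus around $\alpha\cup\beta$ equals
\begin{equation}\label{E:bd}
A\alpha\beta\gamma-A^2\alpha^2-A^{-2}\beta^2-A^2\gamma^2+A^2+A^{-2}.
\end{equation}
If $\alpha$ and $\beta$ meet twice in a four-holed sphere with boundary $b_1,\dots,b_4$, then
\begin{equation}\label{E:two}
\alpha\beta=A^2\gamma+A^{-2}\gamma'+p_\gamma,\qquad \beta\alpha=A^{-2}\gamma+A^2\gamma'+p_\gamma .
\end{equation}
Here $\gamma\ne\gamma'$ are curves which partition the boundary in the same way, and $p_\gamma=b_1b_2+b_3b_4$ if they separate $b_1,b_2$ from $b_3,b_4$. Both \eqref{E:one} and \eqref{E:two} have analogues in which $\alpha,\beta,\gamma$ are permuted cyclically. The skein algebra of the four-holed sphere is generated by $\alpha,\beta,\gamma$ and the $b_k$, and the element
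\begin{equation}\label{E:q}
b_1b_2b_3b_4+b_1^2+b_2^2+b_3^2+b_4^2
\end{equation}
lies in the subalgebra generated by $\alpha,\beta,\gamma,p_\alpha,p_\beta,p_\gamma$.

Let $W$ be a two-holed torus with boundary $c,c'$. Cutting $W$ along a nonseparating curve $\alpha$ and applying~\eqref{E:two}, we obtain relations
\begin{equation}\label{E:W}
\delta\delta'=A^2\epsilon+A^{-2}\epsilon'+\alpha^2+cc',\qquad
\epsilon\delta=A^2\delta'+A^{-2}\delta''+\alpha(c+c'),
\end{equation}
in which $\delta,\delta',\delta''$ are nonseparating in $W$, while $\epsilon,\epsilon'$ bound one-holed tori in $W$.

\subsection{Nonseparating curves}\label{SS:gen}

Suppose that $\Sigma$ has genus $g\ge1$ and $n$ boundary components. We fix the following standard curves. First, $a_1,\dots,a_{2g}$ is a chain: consecutive curves meet once and the others are disjoint. If $g\ge2$, then $a_0$ and $a_0'$ are the boundary components of a neighbourhood of $a_1\cup a_2\cup a_3$. If $n\geq2$, then $d_1=a_1,d_2,\dots,d_n$ are disjoint curves which meet $a_2$ once and miss $a_0,a_3,\dots,a_{2g}$, and consecutive ones bound a pair of pants with a boundary component of $\Sigma$.

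For $1\le k\le\max(n,1)$, let $\Sigma_k$ be a regular neighbourhood of the union of the chain and $d_2,\dots,d_k$. It has genus $g$ and $k$ boundary components. Up to collars $\Sigma=\Sigma_n$ if $n\ge1$, while a closed $\Sigma$ is the union of $\Sigma_1$ and a disc. Let $\mathcal C_k$ consist of the chain, $d_2,\dots,d_k$ and, if $g\ge2$, the curve $a_0$. The twists along $\mathcal C_k$ generate the pure mapping class group of $\Sigma_k$ modulo boundary twists (\cite{LP01}, \cite[Sec.~4.4]{FM12}). The next argument is due to Santharoubane~\cite{Sa24}.

\begin{lemma}\label{L:gen}
The subalgebra of $\Sk(\Sigma_k)$ generated by $\mathcal C_k$ is stable under the pure mapping class group, and contains all nonseparating curves of $\Sigma_k$.
\end{lemma}
\begin{proof}
For $a,b\in\mathcal C_k$, the curve $\tau_a^{\pm1}b$ is either $b$ or, by~\eqref{E:one}, a linear combination of $ab$ and $ba$. This gives the stability. The group is transitive on nonseparating curves.
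\end{proof}

In particular the lemma applies to a two-holed torus, with a chain of three curves as generators.

\subsection{Measured foliations}

For the rest of this section $\Sigma$ contains a nonperipheral curve. Regard its boundary components as marked points, at which one-pronged singularities are allowed. Let $\MF$ be the space of measured foliations, including $0$. It contains the multicurves, and for a multicurve $m$ we put $\ell_m=i(\cdot,m):\MF\to\R_{\ge0}$. \emph{Piecewise linear} will mean continuous, and linear on each cone of a finite polyhedral subdivision. We use the following facts from Thurston's theory~\cite{FLP,PH92}.

\begin{itemize}
\item[(F1)] A maximal system of disjoint, distinct, nonperipheral curves gives Dehn--Thurston coordinates on $\MF$. Each curve $a$ of the system contributes a pair $(\ell_a,t_a)\in\R_{\ge0}\times\R$, with $(0,t)$ and $(0,-t)$ identified. The curve $a$ itself has $t_a=1$ and all other coordinates zero. Where $\ell_a=0$ we have $\ell_b\ge|t_a|\,i(a,b)$ for every curve $b$. The functions $\ell_m$ and the changes of coordinates are piecewise linear. Up to a constant factor, Lebesgue measure does not depend on the coordinates.
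\item[(F2)] The \emph{twist flow} along $a$, on $\{\ell_a>0\}$, adds $t$ to $t_a$ at time $t$. If a foliation is transverse to $a$, the flow cuts it along $a$ and glues it back with a shift of transverse measure $t$. The foliation $\lambda$ reaches $\tau_a\lambda$ at time $\pm\ell_a(\lambda)$. Consequently $\tau_a^N\lambda/N\to\ell_a(\lambda)\,a$ as $N\to\infty$.
\item[(F3)] The positive multiples of curves are dense in $\MF$. There are curves $\mu_1,\dots,\mu_r$ such that the functions $\ell_{\mu_k}$ separate the points of $\MF$.
\item[(F4)] The measure of a simple closed transversal of a foliation, missing the singular and marked points, is its intersection number with the foliation. Almost every $\lambda\in\MF$ has a representative for which every nonperipheral curve is isotopic to such a transversal.
\end{itemize}
Concerning (F4), a curve $a$ with $\ell_a(\lambda)>0$ can be made transverse after Whitehead moves, and almost every $\lambda$ admits no such move. On the torus and the one-holed torus one takes linear foliations.

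Call $\lambda$ \emph{generic} if it is as in (F4) and the numbers $\ell_m(\lambda)$ are distinct for distinct multicurves $m$. The second condition is that of the strict valuations of~\cite{MS21}.

\begin{lemma}\label{L:generic}
Almost every $\lambda\in\MF$ is generic.
\end{lemma}
\begin{proof}
There are countably many multicurves. If $\ell_m=\ell_{m'}$ on a set of positive measure, then this holds on a nonempty open cone $U$. By (F3), $U$ contains a curve $a$ outside the nowhere dense sets $\{\ell_{\mu_k}=0\}$. By (F2), all the $\tau_a^N\mu_k$ lie in $U$ for large $N$. So $\tau_a^{-N}m$ and $\tau_a^{-N}m'$ have the same intersection number with each $\mu_k$, and $m=m'$.
\end{proof}

We write $X_a$ for differentiation along the twist flow of $a$. It applies almost everywhere to locally Lipschitz functions. For a multicurve $m$, let $X_m$ be the sum of the $X_a$ over its components.

\subsection{Leading terms and quantum tori}

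The \emph{degree} of a nonzero $x\in\Sk(\Sigma)$ is the piecewise linear function $\ell_x=\max\ell_m$, where $m$ runs over the multicurves occurring in $x$. At a generic $\lambda$ the maximum is attained by a single $m$, the \emph{leading multicurve} of $x$, and we set $X_x=X_m$ at that point. Finally, put
\[
\omega(x,y)=X_x\ell_y .
\]
The next result is the quantum form of the description of leading terms and of their Poisson brackets in~\cite{MS24}. The relation between twist flows and Thurston's symplectic form goes back to Papadopoulos~\cite{Pa86}. We fix the direction of twisting so that the sign in~\eqref{E:comm} is as stated.

\begin{proposition}\label{P:lead}
Let $x,y\in\Sk(\Sigma)$ be nonzero. Then $xy\neq0$ and $\ell_{xy}=\ell_x+\ell_y$. At a generic $\lambda$, the number $\omega(x,y)$ is an integer, $\omega(y,x)=-\omega(x,y)$, and
\begin{equation}\label{E:comm}
xy=A^{2\omega(x,y)}\,yx+\text{terms of lower degree at }\lambda .
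\end{equation}
\end{proposition}
\begin{proof}
Fix a generic $\lambda$, represented as in (F4). Consider a product of nonperipheral curves, drawn as transversals in general position. Near a crossing take an oriented chart with horizontal leaves. The vertical smoothing keeps the strands transverse and preserves their total measure, whereas the horizontal smoothing lowers it. By (F4), the state with only vertical smoothings is a multicurve whose degree at $\lambda$ is the sum of the degrees of the factors. All other states have lower degree. Its coefficient is $A^{\sum\sigma_p}$, where $\sigma_p=\pm1$ records which smoothing is vertical at the crossing $p$.

A multicurve is the product of its components and $Z$ is a domain. Hence $xy\ne0$ and $\ell_{xy}=\ell_x+\ell_y$ at generic points, and so everywhere by continuity.

Now take two curves $a$ and $b$. Exchanging them changes every $\sigma_p$, so $ab=A^{2\sum\sigma_p}ba$ up to lower terms. Choose the chart at $p$ so that $a$ is the vertical axis. Up to one overall sign convention, $\sigma_p$ is the sign of the slope of $b$. Cut along $a$, shift the right side upwards by a small amount $t$, and reconnect $b$ near each crossing. Then $b$ remains transverse, and its measure changes by $t\sum\sigma_p$. By (F2) and (F4), $X_a\ell_b=\sum\sigma_p$. This proves the remaining assertions for curves. The general case follows by applying them to the components of the leading multicurves of $x$ and $y$.
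\end{proof}

Thus the graded algebra attached to a generic $\lambda$ is a twisted monoid algebra over $Z$. Inverting the multicurves turns it into a quantum torus, with commutation exponents $\omega$. We also recover the results of~\cite{PS19} that $\Sk(\Sigma)$ is a domain and, by the next corollary, that its center is $Z$.

\begin{corollary}\label{C:comm}
Let $a$ be a nonperipheral curve and $x\ne0$. If $|\omega(a,x)|\le C$ at all generic points, then $\ell_x(a)\le C$. In particular, $x$ commutes with $a$ if and only if $\ell_x(a)=0$.
\end{corollary}
\begin{proof}
For almost every $\lambda$, integration along the twist flow gives $\ell_x(\tau_a^N\lambda)\le\ell_x(\lambda)+CN\ell_a(\lambda)$. Divide by $N$ and use (F2). If $x$ commutes with $a$, we can take $C=0$ by~\eqref{E:comm}. Conversely, disjoint curves commute.
\end{proof}

\section{Homomorphisms and automorphisms of $\Sk(\Sigma)$}\label{S:hom}

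In this section we prove the results announced in the introduction, assuming one theorem whose proof is postponed.

Let $Q\in\K^*$ not be a root of unity. A \emph{$Q$-ladder} for an element $x$ is a sequence $(y_n)_{n\in\Z}$ of elements, not all zero, such that
\begin{equation}\label{E:lad}
xy_n=Qy_{n+1}+Q^{-1}y_{n-1},\qquad y_nx=Q^{-1}y_{n+1}+Qy_{n-1}.
\end{equation}
If $i(\alpha,\beta)=1$, the successive twists of $\beta$ along $\alpha$ form an $A$-ladder for $\alpha$, by~\eqref{E:one}. In a four-holed sphere, let $\beta_n$ be the successive half twists of $\beta$ along $\alpha$. By~\eqref{E:two}, the commutators $\alpha\beta_n-\beta_n\alpha$ form an $A^2$-ladder for $\alpha$.

The postponed result is Theorem~\ref{T:lad}, whose proof uses only Section~\ref{S:basic}. It says that \emph{if a noncentral element $x$ of a skein algebra has a $Q$-ladder, then $Q^2=A^{2e}$ for an integer $e\neq0$, and $x$ is a polynomial over the center in a single nonperipheral curve, of degree dividing $e$.}

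\subsection{Images of the nonseparating curves}

Until Theorem~\ref{T:main} we fix a homomorphism $\psi:\Sk(\Sigma)\to\Sk(\Sigma')$. We assume that $\Sigma$ has genus $g\ge2$, or that $g=1$ and $\psi$ is injective. Let $Z'$ be the center of $\Sk(\Sigma')$.

\begin{lemma}\label{L:noncomm}
If $i(\alpha,\beta)=1$, then $\psi(\alpha)$ and $\psi(\beta)$ do not commute.
\end{lemma}
\begin{proof}
This is clear if $\psi$ is injective, so let $g\ge2$. Put $r=A+A^{-1}$ and $s=A^2+A^{-2}$. Suppose that $x=\psi(\alpha)$ and $y=\psi(\beta)$ commute, and let $z=\psi(\gamma)$. Then~\eqref{E:one} and its cyclic analogues give $xy=rz$, $yz=rx$ and $zx=ry$. As $\Sk(\Sigma')$ is a domain, either $x=y=0$ or $x,y\in\{\pm r\}$. Any two nonseparating curves are joined by a sequence in which consecutive curves meet once. So the nonseparating curves all go to $0$, or all go to $\pm r$.

After composing $\psi$ with a sign change, we may assume that $a_1,a_2,a_3$ have a common image $r_0\in\{0,r\}$. Let $W$ be the two-holed torus around them. By~\eqref{E:one}, the maps $\psi\tau_{a_k}^{\pm1}$ with $1\le k\le3$ agree with $\psi$ on these three curves. By Lemma~\ref{L:gen}, $\psi$ is therefore equal to $r_0$ on every nonseparating curve of $W$. By~\eqref{E:bd}, it sends the boundary of every one-holed torus in $W$ to $\kappa=r_0^2(1-s)+s$. Now~\eqref{E:W} yields
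\[
\psi(a_0a_0')=-s\kappa,\qquad r_0\,\psi(a_0+a_0')=r_0(\kappa-s).
\]
The curves $a_0,a_0'$ are nonseparating in $\Sigma$. If $r_0=0$, we get $s^2=0$. If $r_0=r$, one of $\psi(a_0),\psi(a_0')$ equals $-s$, so $s^2=r^2=s+2$ and $s\in\{2,-1\}$. In each case $A$ is a root of unity, a contradiction.
\end{proof}

\begin{proposition}\label{P:curves}
For every nonseparating curve $\alpha$ of $\Sigma$ there is a curve $f(\alpha)$ of $\Sigma'$ with $\psi(\alpha)=\pm f(\alpha)$. If $i(\alpha,\beta)\le1$, then $i(f(\alpha),f(\beta))=i(\alpha,\beta)$.
\end{proposition}
\begin{proof}
By Lemma~\ref{L:noncomm}, $\psi(\alpha)$ is noncentral and has an $A$-ladder. Theorem~\ref{T:lad}, with $e=1$, gives
\[
\psi(\alpha)=u_\alpha f(\alpha)+v_\alpha,\qquad u_\alpha,v_\alpha\in Z',\quad u_\alpha\neq0,
\]
where $f(\alpha)$ is a nonperipheral curve. By Corollary~\ref{C:comm}, $f$ preserves disjointness.

Let $\alpha,\beta,\gamma,\gamma'$ be as in~\eqref{E:one}, with images $a,b,c,c'$ under $f$, and put $x=\psi(\alpha)$, $y=\psi(\beta)$. Since $x$ and $y$ do not commute, $i(a,b)>0$. We have
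\begin{equation}\label{E:gamma}
(A^2-A^{-2})\psi(\gamma)=Axy-A^{-1}yx,\qquad (A^2-A^{-2})\psi(\gamma')=Ayx-A^{-1}xy .
\end{equation}
Together with~\eqref{E:one}, this gives $\max(\ell_c,\ell_{c'})=\ell_a+\ell_b$.

Suppose that $\omega(a,b)\ne\pm1$ at some generic $\lambda$. By~\eqref{E:comm}, the leading terms do not cancel in either part of~\eqref{E:gamma}. So $\ell_c(\lambda)=\ell_{c'}(\lambda)$, whence $c=c'$ and $\ell_c=\ell_a+\ell_b$. Evaluating at $c$ gives $i(a,c)=0$, and then evaluating at $a$ gives $i(a,b)=0$, which is false. Hence $\omega(a,b)=\pm1$ at all generic points, and $i(a,b)=1$ by Corollary~\ref{C:comm}.

We can now expand~\eqref{E:gamma} by means of~\eqref{E:one} in $\Sigma'$:
\[
\psi(\gamma)=u_\alpha u_\beta\,c''+(A+A^{-1})^{-1}(u_\alpha v_\beta\,a+v_\alpha u_\beta\,b+v_\alpha v_\beta),
\]
where $c''$ is a nonperipheral curve different from $a$ and $b$. Only one nonperipheral curve occurs in $\psi(\gamma)$. Thus $v_\alpha=v_\beta=0$ and $u_\gamma=u_\alpha u_\beta$. Cyclically, $u_\beta=u_\gamma u_\alpha$, so $u_\alpha^2=1$.
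\end{proof}

\subsection{Construction of the embedding}

We use the subsurfaces $\Sigma_k$ of Section~\ref{SS:gen}, and still write $\psi$ for the composite $\Sk(\Sigma_k)\to\Sk(\Sigma)\to\Sk(\Sigma')$. Let $Y\subset\Sigma'$ be a subsurface which is not contained in a disc. We denote by $\widehat Y$ the union of $Y$ and the discs bounded by its inessential boundary components. It is incompressible, so intersection numbers of curves in $\widehat Y$ can be computed in $\widehat Y$.

\begin{lemma}\label{L:pair}
Let $\theta=j_*\chi:\Sk(\Sigma_k)\to\Sk(\Sigma')$ be geometric, and let $W\subset\Sigma_k$ be a two-holed torus with boundary $c,c'$. If $\psi=\theta$ on the nonseparating curves of $W$, then $\psi(c),\psi(c')$ are equal to $\theta(c),\theta(c')$ in some order.
\end{lemma}
\begin{proof}
By~\eqref{E:bd} and~\eqref{E:W}, the two maps agree on $cc'$ and $\alpha(c+c')$. As $\psi(\alpha)=\theta(\alpha)\ne0$, they agree on $c+c'$. So $u=\psi(c-c')$ and $v=\theta(c-c')$ satisfy $u^2=v^2$, and it suffices to show that $u=\pm v$. This is clear if $v=0$. Otherwise $\ell_u=\ell_v$, and this function vanishes at those of $j(c),j(c')$ which are nonperipheral curves. By Corollary~\ref{C:comm}, $u$ commutes with $v$. Hence $(u-v)(u+v)=0$.
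\end{proof}

\begin{lemma}\label{L:all}
If $\psi$ agrees on $\mathcal C_k$ with a geometric homomorphism $\theta=j_*\chi$ defined on $\Sk(\Sigma_k)$, then $\psi$ is geometric on $\Sk(\Sigma_k)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{L:gen} and~\eqref{E:bd}, $\psi=\theta$ on the nonseparating curves of $\Sigma_k$ and on the boundaries of one-holed tori. Let $c$ be any other curve of $\Sigma_k$. Joining $c$ by an arc to a one-holed torus disjoint from it, we get a two-holed torus $W$ bounded by $c$ and a separating curve $c'$. If $\psi(c)\neq\theta(c)$, Lemma~\ref{L:pair} gives
\begin{equation}\label{E:swap}
\psi(c)=\theta(c'),\qquad\psi(c')=\theta(c),
\end{equation}
a condition symmetric in $c$ and $c'$. By Corollary~\ref{C:comm}, it implies that $i(j(\delta),j(c'))=0$ for every nonseparating curve $\delta$ disjoint from $c$.

Let $g\ge2$. By symmetry, assume that the component of $\Sigma_k\setminus W$ beyond $c'$ has positive genus. Choose $\delta$ disjoint from $c$, meeting some curve of $W$ once and some curve beyond $c'$ once. In $\widehat{j(\Sigma_k)}$ the curve $j(c')$ separates, and $j(\delta)$ cannot be isotoped to either side of it. This excludes~\eqref{E:swap}.

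Let $g=1$, so that $\psi$ is injective on $\Sk(\Sigma)$. If $k=1$, there is no curve $c$ to consider. If $k=2$, then $c,c'$ are the boundary components of $\Sigma_2$. The hyperelliptic involution exchanges them and fixes all other curves, so in case~\eqref{E:swap} it suffices to compose $j$ with it.

Finally let $g=1$ and $k\ge3$. Each boundary component of $\Sigma_k$ bounds a pair of pants with two distinct curves among $d_1,\dots,d_k$, and their images under $j$ are distinct by injectivity. So $j(\Sigma_k)$ is incompressible. By symmetry, assume that at least two boundary components lie beyond $c'$. A nonseparating curve $\delta$ which misses $c$ and passes between two of them has $i(\delta,c')>0$. This again excludes~\eqref{E:swap}.
\end{proof}

\begin{lemma}\label{L:step}
Let $1\le k<n$. If $\psi$ is geometric on $\Sk(\Sigma_k)$, then it is geometric on $\Sk(\Sigma_{k+1})$.
\end{lemma}
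\begin{proof}
Write $\psi=j_*\chi$ on $\Sk(\Sigma_k)$, with $j(\Sigma_k)$ in the interior of $\Sigma'$. The curve $d_{k+1}$ meets $\Sigma_k$ in one arc, which crosses $a_2$ once and has both ends on the same boundary component. Remove a strip around this arc from $\Sigma_k$, and call the resulting surface $X$. The curve $a_2$ meets two boundary components of $X$ once each, and misses the others. Put $Y=\widehat{j(X)}$ and $d=f(d_{k+1})$.

Since $d_{k+1}$ commutes with the curves of $X$, Corollary~\ref{C:comm} shows that $d$ has zero intersection number with every curve of $Y$. So we can isotope $d$ off $Y$. By Proposition~\ref{P:curves}, $i(d,j(a_2))=1$. If $d$ meets $j(a_2)$ more than once, these two curves bound a bigon. Each component of $\partial Y$ is essential, misses $d$ and meets $j(a_2)$ at most once, so it misses the bigon. Hence the bigon is disjoint from $Y$, and we can remove it while keeping $d$ off $Y$.

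We may thus assume that $d$ misses $j(X)$ and crosses $j(a_2)$ once. After shrinking the image of the strip towards $j(a_2)$, the curve $d$ meets $j(\Sigma_k)$ in a single arc, parallel to the image of $d_{k+1}\cap\Sigma_k$. Attaching a band along the rest of $d$ extends $j$ to an orientation preserving embedding of $\Sigma_{k+1}$ with $j(d_{k+1})=d$.

In homology modulo $2$, the class of $d_{k+1}$ spans a complement of $H_1(\Sigma_k)$ in $H_1(\Sigma_{k+1})$. So $\chi$ extends in such a way that $j_*\chi(d_{k+1})=\psi(d_{k+1})$. Now apply Lemma~\ref{L:all}.
\end{proof}

\begin{theorem}\label{T:main}
Let $\psi:\Sk(\Sigma)\to\Sk(\Sigma')$ be a homomorphism. Assume that $\Sigma$ has genus at least two, or that $\Sigma$ has genus one and $\psi$ is injective. Then $\psi=j_*\chi$ for an orientation preserving embedding $j:\Sigma\to\Sigma'$ and a class $\chi\in H^1(\Sigma;\Z/2)$.
\end{theorem}
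\begin{proof}
By Proposition~\ref{P:curves}, the curves $f(a_1),\dots,f(a_{2g})$ can be drawn as a chain, using parallel copies should two of them coincide. An oriented regular neighbourhood of a chain is determined by the length of the chain. So there is an orientation preserving embedding $j:\Sigma_1\to\Sigma'$ with $j(a_k)=f(a_k)$ for $1\le k\le2g$. These $a_k$ form a basis of $H_1(\Sigma_1;\Z/2)$. We can therefore choose $\chi$ so that $\theta=j_*\chi$ agrees with $\psi$ on them.

If $g\ge2$, apply Lemmas~\ref{L:gen} and~\ref{L:pair} to a neighbourhood of $a_1\cup a_2\cup a_3$. They show that $\psi(a_0)$ is $\theta(a_0)$ or $\theta(a_0')$. The hyperelliptic involution of $\Sigma_1$ preserves each curve of the chain and exchanges $a_0$ and $a_0'$. Composing $j$ with it if necessary, we get $\psi=\theta$ on $\mathcal C_1$.

By Lemma~\ref{L:all}, $\psi$ is geometric on $\Sk(\Sigma_1)$. If $\Sigma$ has boundary, we conclude by induction with Lemma~\ref{L:step}. If $\Sigma$ is closed, then $\psi(\partial\Sigma_1)$ is a scalar, so $j(\partial\Sigma_1)$ bounds a disc outside $j(\Sigma_1)$. Thus $j$ and $\chi$ extend to $\Sigma$, and the result follows because $\Sk(\Sigma_1)\to\Sk(\Sigma)$ is onto.
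\end{proof}

\begin{corollary}
Let $\Sigma$ be closed, of genus at least two. Every homomorphism $\Sk(\Sigma)\to\Sk(\Sigma')$ is an isomorphism, and none exists unless $\Sigma'$ is homeomorphic to $\Sigma$.
\end{corollary}

\subsection{Determination of $\aut\Sk(\Sigma)$}

It remains to deal with genus zero.

\begin{proposition}\label{P:planar}
Let $\Sigma,\Sigma'$ be spheres with at least four holes. Every isomorphism $\phi:\Sk(\Sigma)\to\Sk(\Sigma')$ has the form $h_*\chi$, with $h$ an orientation preserving homeomorphism.
\end{proposition}
\begin{proof}
Since $\phi(Z)=Z'$, both surfaces have the same number $n$ of holes. Every nonperipheral curve has an $A^2$-ladder. Applying Theorem~\ref{T:lad} to its image, for both $\phi$ and $\phi^{-1}$, we get a bijection $f$ between the sets of nonperipheral curves with $\phi(Z[\alpha])=Z'[f(\alpha)]$. So $\phi(\alpha)=u_\alpha f(\alpha)+v_\alpha$ with $u_\alpha\in\K^*$ and $v_\alpha\in Z'$.

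By Corollary~\ref{C:comm}, $f$ and $f^{-1}$ preserve disjointness. For $n\ge5$, every such bijection is induced by a homeomorphism $h$, by the theorem of Korkmaz and Luo~\cite{Ko99,Lu00}. For $n=4$, fix $\alpha,\beta$ as in~\eqref{E:two}. As $f(\gamma)\neq f(\gamma')$, the comparison of leading terms in Proposition~\ref{P:curves} gives $\omega(f(\alpha),f(\beta))=\pm2$ at generic points. Hence $i(f(\alpha),f(\beta))=2$, and we choose an orientation preserving $h$ which agrees with $f$ on $\alpha$ and $\beta$.

Let $\alpha,\beta$ be this pair if $n=4$, and any pair meeting twice in an incompressible four-holed sphere if $n\ge5$. Apply $\phi$ to
\[
A^2\alpha\beta-A^{-2}\beta\alpha=(A^4-A^{-4})\gamma+(A^2-A^{-2})p_\gamma .
\]
The element $\phi(p_\gamma)$ is a polynomial over $Z'$ in the curves $h(b_k)$. Comparing the coefficients of the other curves, we find that $v_\alpha=v_\beta=0$, that $h$ preserves the orientation, that $f(\gamma)=h(\gamma)$, and that $u_\gamma=u_\alpha u_\beta$. The cyclic analogues then give $v_\gamma=0$, $u_\alpha,u_\beta,u_\gamma\in\{\pm1\}$ and $\phi(p_\gamma)=u_\gamma h_*(p_\gamma)$. Replacing $\phi$ by $h_*^{-1}\phi$, we assume that $h$ is the identity.

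Let $n\ge5$. Any peripheral curve occurs as $b_3$ in a four-holed sphere with $b_1,b_2,b_3$ peripheral and $b_4$ not. From $\phi(b_1b_2+b_3b_4)=\pm(b_1b_2+b_3b_4)$ we get $\phi(b_3)=\pm b_3$. So $\phi(c)=u_cc$, with $u_c=\pm1$, for every curve $c$. The relations $\phi(p_\gamma)=u_\gamma p_\gamma$ now say that the three signs around an incompressible pair of pants have product $1$. By induction, $u_c$ is the product of the signs of the holes on either side of $c$. Thus $\phi$ is given by a class in $H^1(\Sigma;\Z/2)$.

Let $n=4$. After a sign change, $\phi$ fixes $\alpha,\beta,\gamma,p_\alpha,p_\beta,p_\gamma$, and hence also~\eqref{E:q}. Unique factorization, applied to
\[
(b_1b_2+b_3b_4)\pm(b_1b_3+b_2b_4)=(b_1\pm b_4)(b_2\pm b_3),
\]
shows that the $\phi(b_k)$ are linear forms in $b_1,\dots,b_4$. Therefore $\phi$ fixes both homogeneous components of~\eqref{E:q}, and so permutes the $b_k$ up to sign. Since it fixes $p_\alpha,p_\beta,p_\gamma$, the permutation lies in the Klein four-group and the four signs are equal. These permutations are realized by involutions of $\Sigma$ which preserve the orientation and all nonperipheral curves. A common sign is realized by a class $\chi$ which vanishes on those curves.
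\end{proof}

Let $\Mod(\Sigma)$ be the group of isotopy classes of orientation preserving homeomorphisms of $\Sigma$, which may move and permute the boundary components. Let $K$ be the subgroup fixing every curve, including the peripheral ones. When $\Sk(\Sigma)$ is noncommutative, $K$ is trivial except for the torus, the one-holed torus and the closed surface of genus two, where it is generated by the hyperelliptic involution~\cite[Sec.~3.4]{FM12}.

\begin{theorem}\label{T:aut}
Suppose that $\Sigma$ is not a sphere with at most three holes. Every isomorphism $\Sk(\Sigma)\to\Sk(\Sigma')$ has the form $h_*\chi$, with $h$ an orientation preserving homeomorphism. In particular,
\[
\aut\Sk(\Sigma)\cong H^1(\Sigma;\Z/2)\rtimes\bigl(\Mod(\Sigma)/K\bigr).
\]
\end{theorem}
\begin{proof}
If both surfaces have genus zero, use Proposition~\ref{P:planar}. Otherwise, passing to the inverse if necessary, assume that $\Sigma$ has positive genus, and write the isomorphism as $j_*\chi$ by Theorem~\ref{T:main}. A boundary component of $\Sigma$ goes to a nonscalar central element, hence to a peripheral curve. So the complement of $j(\Sigma)$ consists of collars, and $j$ is isotopic to a homeomorphism.

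Curves span $H_1(\Sigma;\Z/2)$, so $H^1(\Sigma;\Z/2)$ acts faithfully. It is normalized by $\Mod(\Sigma)/K$, and meets this group trivially because curves are linearly independent.
\end{proof}

The parameter can be recovered as well.

\begin{corollary}
Let $\Sigma,\Sigma'$ have positive genus, and let $A,B$ not be roots of unity. Then $\Sk_B(\Sigma)\cong\Sk_A(\Sigma')$ if and only if the surfaces are homeomorphic and $B\in\{\pm A,\pm A^{-1}\}$.
\end{corollary}
\begin{proof}
Given an isomorphism, Theorem~\ref{T:lad} yields $B^2=A^{2e}$ and $A^2=B^{2e'}$, so $e=\pm1$. An orientation reversing homeomorphism gives $\Sk_{A^{-1}}(\Sigma)\cong\Sk_A(\Sigma)$, and a spin structure gives $\Sk_{-A}(\Sigma)\cong\Sk_A(\Sigma)$~\cite{Ba99}. Both implications now follow from Theorem~\ref{T:aut}.
\end{proof}

\section{Ladders in $\Sk(\Sigma)$}\label{S:lad}

We now prove the theorem on ladders used above. The surface $\Sigma$ is again any surface containing a nonperipheral curve. All integrals are taken over $\MF$, for the measure in (F1).

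\subsection{The vector field of a skein}

Each $X_x$ is divergence free, in the following sense.

\begin{lemma}\label{L:div}
Let $x\ne0$, and let $h$ be a Lipschitz function on $\MF$ with compact support. Then $\int X_xh=0$.
\end{lemma}
\begin{proof}
For a curve $a$ we have $X_a=\partial/\partial t_a$ in suitable coordinates, and the claim follows from Fubini's theorem. So it holds for multicurves. Let $m_1,\dots,m_N$ be the multicurves occurring in $x$. For $T>0$ put
\[
p_k=\exp(T\ell_{m_k})\Big/\sum_l\exp(T\ell_{m_l}).
\]
Since $\omega$ is antisymmetric, almost everywhere
\[
\sum_kX_{m_k}p_k=T\sum_kp_k\,\omega(m_k,m_k)-T\sum_{k,l}p_kp_l\,\omega(m_k,m_l)=0 .
\]
Hence $0=\sum_k\int X_{m_k}(p_kh)=\int\sum_kp_kX_{m_k}h$. Let $T\to\infty$. At a generic point, $p_k$ tends to $1$ if $m_k$ is the leading multicurve, and to $0$ otherwise. We conclude by dominated convergence.
\end{proof}

\subsection{Degrees along a ladder}

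Fix a noncentral element $x$ with a $Q$-ladder $(y_n)$. By~\eqref{E:lad}, $y_{n+1}$ and $y_{n-1}$ span the same vector space as $xy_n$ and $y_nx$. So no $y_n$ is zero, and
\begin{equation}\label{E:max}
\max(\ell_{y_{n-1}},\ell_{y_{n+1}})=\ell_{y_n}+\ell_x .
\end{equation}
Expanding both sides of $(y_{n+1}x)y_n=y_{n+1}(xy_n)$ shows that
\[
z=y_{n+1}y_{n-1}-Q^2y_n^2
\]
does not depend on $n$.

\begin{lemma}\label{L:rise}
We have $z\neq0$, and $Q^2=A^{2e}$ for a unique integer $e\neq0$. Let $\lambda$ be generic and $N>1+\ell_{y_0}(\lambda)/\ell_x(\lambda)$. Then, at the point $\lambda$:
\begin{enumerate}
\item $\omega(x,y_N)=e$;
\item $\ell_{y_N}-N\ell_x$ is equal to $\ell_{y_0}$ or to $\ell_z-\ell_{y_0}-2\ell_x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $L=\ell_x(\lambda)>0$ and $D_n=\ell_{y_n}(\lambda)\ge0$. Call $n$ \emph{rising} if $D_{n+1}=D_n+L$. By~\eqref{E:max}, if $n$ is rising then so is $n+1$, and if $n$ is not rising then $D_{n-1}=D_n+L$. The $D_n$ are bounded below, so both kinds of index occur. Let $k$ be the least rising index. Then
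\[
D_n=D_k+(n-k)L\quad(n\ge k),\qquad D_n=D_{k-1}+(k-1-n)L\quad(n\le k-1),
\]
and $D_k<D_{k-1}+L$. It follows that $D_{k+1}+D_{k-1}>2D_k$. Thus $z\ne0$ and $\ell_z(\lambda)=D_{k+1}+D_{k-1}$.

If $k\le0$, then $N>k$ and $D_N-NL=D_0$. If $k\ge1$, then $D_0=D_{k-1}+(k-1)L$, so again $N>k$, and
\[
D_N-NL=D_{k+1}-(k+1)L=\ell_z(\lambda)-D_0-2L .
\]
This proves the second assertion.

As $N>k$, we have $D_{N-1}<D_{N+1}$. So~\eqref{E:lad} gives $xy_N=Q^2y_Nx$ up to terms of lower degree at $\lambda$. Comparing with~\eqref{E:comm}, we obtain $Q^2=A^{2\omega(x,y_N)}$. This proves the rest, since neither $A$ nor $Q$ is a root of unity.
\end{proof}

\subsection{Elements with a ladder}

\begin{theorem}\label{T:lad}
Let $x\in\Sk(\Sigma)$ be a noncentral element with a $Q$-ladder. Then $Q^2=A^{2e}$ for an integer $e\ne0$, and $x$ is a polynomial over $Z$ in a single nonperipheral curve, of degree dividing $e$.
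\end{theorem}
\begin{proof}
The integer $e$ is given by Lemma~\ref{L:rise}. Let $w=\mu_1+\dots+\mu_r$, with distinct curves $\mu_k$ as in (F3). Then $\ell_w$ vanishes only at $0$, so $\{\ell_w\le1\}$ is compact. Put $\rho=\max(0,1-\ell_w)$ and
\[
V(\ve)=\int_{\ell_x\le\ve}\rho,\qquad U(\ve)=\mathrm{vol}\{\ell_x\le\ve,\ \ell_w\le1\}.
\]
The proof has three steps.

\medskip
$\bullet$ {\it Step 1: There is a constant $C$ such that, for all $\ve>0$,}
\begin{equation}\label{E:vol}
|2V(2\ve)-V(\ve)-V(3\ve)|\le C\ve\,U(3\ve).
\end{equation}

Let $\eta(t)=\max(0,1-|t-2|)$ and $h=\eta(\ell_x/\ve)\,\rho$. This Lipschitz function is supported on the compact set $E=\{\ve\le\ell_x\le3\ve,\ \ell_w\le1\}$. Choose $N$, depending on $\ve$, so that $N>1+\ell_{y_0}/\ell_x$ on $E$. Put
\[
Y=X_{y_N}-NX_x .
\]
By Lemma~\ref{L:rise} and the antisymmetry of $\omega$, almost everywhere on $E$ we have
\[
Y\ell_x=-e,\qquad Y\ell_w=-X_w(\ell_{y_N}-N\ell_x).
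\]
Two piecewise linear functions have the same differential at almost every point where they agree. By the second part of Lemma~\ref{L:rise}, $-Y\ell_w$ is therefore equal to $X_w\ell_{y_0}$ or $X_w(\ell_z-\ell_{y_0}-2\ell_x)$ almost everywhere on $E$. So $|Y\rho|\le C$ almost everywhere on $E$, with $C$ independent of $N$ and $\ve$.

By Lemma~\ref{L:div}, $\int Yh=0$, that is,
\[
\frac e\ve\int\eta'(\ell_x/\ve)\,\rho=\int\eta(\ell_x/\ve)\,Y\rho .
\]
The integral on the left is $2V(2\ve)-V(\ve)-V(3\ve)$. The one on the right has absolute value at most $C\,U(3\ve)$. As $|e|\ge1$, we get~\eqref{E:vol}.

\medskip
$\bullet$ {\it Step 2: The function $\ell_x$ vanishes on a cone of codimension one.}

\medskip
Subdivide $\MF$ into finitely many simplicial cones on which $\ell_x$ and $\ell_w$ are linear. On a cone of top dimension $d$, choose coordinates $u_1,\dots,u_d\ge0$ such that
\[
\ell_w=u_1+\dots+u_d,\qquad \ell_x=c_1u_1+\dots+c_ku_k,\qquad c_1,\dots,c_k>0 .
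\]
Here $k\ge1$, as $\ell_x>0$ at generic points. The zero set of $\ell_x$ in this cone is a face of codimension $k$. Rescale $u_1,\dots,u_k$ by $\ve$. We see that, as $\ve\to0$, the cone contributes $O(\ve^k)$ to $U(\ve)$, and that its contribution to $V(\ve)$ is asymptotic to a positive multiple of $\ve^k$.

Let $k_0$ be the least value of $k$ over these cones. Then $U(\ve)=O(\ve^{k_0})$ and $V(\ve)\sim c\,\ve^{k_0}$ with $c>0$. Dividing~\eqref{E:vol} by $\ve^{k_0}$ and letting $\ve\to0$ gives
\[
2\cdot2^{k_0}=1+3^{k_0}.
\]
By strict convexity of $t\mapsto t^k$ for $k\geq 2$, this forces $k_0=1$.

\medskip
$\bullet$ {\it Step 3: Only one nonperipheral curve occurs in $x$.}

\medskip
Suppose that two distinct curves $a,b$ are components of multicurves occurring in $x$. Then $\ell_a=\ell_b=0$ wherever $\ell_x=0$. If $a$ and $b$ are disjoint, we can take $\ell_a$ and $\ell_b$ as two of the coordinates in (F1). If they intersect, (F1) shows that $\ell_a=t_a=0$ wherever $\ell_x=0$. In both cases the zero set of $\ell_x$ has codimension at least two, contrary to Step~2.

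So $x\in Z[a]$ for one curve $a$. If $x$ has degree $s$ in $a$, its leading multicurve consists of $s$ copies of $a$. At a generic point and for large $N$, Lemma~\ref{L:rise} gives $e=\omega(x,y_N)=s\,\omega(a,y_N)$. Hence $s$ divides $e$.
\end{proof}

This completes the proofs of Theorems~\ref{T:main} and~\ref{T:aut}.

\end{document}
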